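\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\bw}{\mathrm{bw}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Linear layouts with local growth guarantees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the largest possible ratio between the bandwidth and the local density of an $n$-vertex graph is $\Theta((\log n)^2/\log\log n)$. For planar graphs, and for every proper minor-closed class that contains all trees, it is $\Theta(\log n)$. Both upper bounds come from one theorem, which maps a metric space whose balls grow at most linearly into the real line by a Lipschitz function with well-separated values. The proof charges the cost of separating a set to its local growth, and arranges for these charges to telescope above each point of the line.
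\end{abstract}

\maketitle

\section{Introduction}

The bandwidth of a graph measures how well its vertices can be arranged on a line if every edge has to be short. The simplest obstruction to such an arrangement is a ball that contains too many vertices. We determine, up to universal constant factors, how far this obstruction can be from the truth. Section~\ref{sec:informal} describes the results briefly, Section~\ref{sec:statements} states them precisely, and Section~\ref{sec:history} discusses earlier work and the ideas of the proof.

\subsection{Informal overview}\label{sec:informal}
Let $G$ be an $n$-vertex graph with at least one edge. Its \emph{bandwidth} $\bw(G)$ is the minimum, over all numberings of the vertices by $1,\ldots,n$, of the largest difference between the numbers of two adjacent vertices. Its \emph{local density} is
\[
D=D(G)=\max_{x,\ r>0}\frac{|B(x,r)|-1}{r},
\]
where $B(x,r)$ is the closed ball in the shortest-path metric. Counting shows that $D\le 2\bw(G)$.

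Erd\H{o}s conjectured in 1973 that $\bw(G)=O(D)$; see~\cite{CCDG}. Chv\'atalov\'a~\cite{Chv} disproved this with trees for which $\bw(G)/D$ has order $\log n$. Feige~\cite{Fei} showed that the ratio is at most polylogarithmic in $n$, and the best upper bounds in the literature are $O((\log n)^{7/2})$ in general~\cite{KLMN} and $O((\log n)^3)$ for planar graphs~\cite{Rao}. We show that the correct orders of magnitude are $(\log n)^2/\log\log n$ and $\log n$, respectively.

\subsection{Detailed technical statements and background}\label{sec:statements}
A metric space is \emph{$\lambda$-doubling} if each ball can be covered by $\lambda$ balls of half its radius. It is \emph{$(N,\Gamma)$-Nagata} if for every $s>0$ it has a cover by sets of diameter at most $\Gamma s$, divided into $N$ classes, such that distinct sets in the same class are at distance greater than $s$. Our main result is the following theorem.\footnote{Logarithms are natural. We write $a\lesssim b$ if $a\le Cb$ for a universal constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$. Subscripts record the parameters on which $C$ may depend. We write $|E|$ for the cardinality of a finite set and for the Lebesgue measure of a subset of $\R$.}

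\begin{theorem}\label{thm:main}
Let $(\MM,d)$ be a metric space with $n\ge2$ points such that
\begin{equation}\label{eq:density}
\forall x\in\MM,\ \forall r\ge0,\qquad |B(x,r)|\le 1+\frac rL .
\end{equation}
Suppose that one of the following holds.
\begin{enumerate}[(i)]
\item $\MM$ is $\lambda$-doubling with $\lambda\ge16$, and $L\ge K(\log n)\frac{\log\lambda}{\log\log\lambda}$, where $K$ is a sufficiently large universal constant.
\item $\MM$ is $(N,\Gamma)$-Nagata and $L\ge K\log n$, where $K$ is sufficiently large in terms of $N$ and $\Gamma$.
\end{enumerate}
Then there is a $1$-Lipschitz function $F:\MM\to\R$ with $|F(x)-F(y)|\ge\frac12$ for all distinct $x,y\in\MM$.
\end{theorem}

\begin{theorem}\label{thm:graphs}
Every $n$-vertex graph $G$ of local density $D\ge1$ satisfies
\begin{equation}\label{eq:upper}
\bw(G)\lesssim D(\log n)\frac{\log(16D)}{\log\log(16D)} .
\end{equation}
If $G$ has no $K_h$ minor, then $\bw(G)\lesssim_h D\log n$.
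\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:graphs} assuming Theorem~\ref{thm:main}]
We may treat each connected component separately. A connected graph of local density at most $D$ is $9D$-doubling. Indeed, a ball of radius $r\le8$ has at most $9D$ points. If $r>8$, take a maximal subset of $B(x,r)$ whose pairwise distances exceed $r/2$. If it has more than one point, then the balls of radius $r/4$ about its points are disjoint, lie in $B(x,2r)$, and by connectivity have at least $r/4$ points each. So there are at most $9D$ of them. Also, a connected graph with no $K_h$ minor is $(N,\Gamma)$-Nagata for some $N,\Gamma$ that depend only on $h$; this is proved in~\cite{OR}, building on~\cite{KPR}.

Let $L$ be the smallest value that Theorem~\ref{thm:main} allows, with $\lambda=16D$ in case (i). After the graph metric is multiplied by $DL$, it satisfies~\eqref{eq:density}. Numbering the vertices in the order of their values under $F$ gives bandwidth at most $2DL$.
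\end{proof}

\begin{theorem}\label{thm:lower}
There is a universal constant $k_0$ such that for all integers $m\ge k\ge k_0$ there is a graph of maximum degree $4$, with at most $2^{7m}$ vertices, whose local density is $O(2^k/k)$ and whose bandwidth is $\Omega(2^km/\log m)$.
\end{theorem}

\subsection{Combinatorial and algorithmic consequences}

\begin{corollary}[the gap between bandwidth and local density]\label{cor:gap}
For $n\ge3$, the maximum of $\bw(G)/D(G)$ over all $n$-vertex graphs is $\Theta((\log n)^2/\log\log n)$. Over the $n$-vertex members of a proper minor-closed class that contains all trees, it is $\Theta(\log n)$, with constants that depend on the class.
\end{corollary}

The upper bounds follow from Theorem~\ref{thm:graphs}, since $D\le n$. The first lower bound is Theorem~\ref{thm:lower} with $k=m=\lfloor(\log_2n)/7\rfloor$, after adding isolated vertices. The second is due to Chv\'atalov\'a~\cite{Chv}.

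Distel, Dujmovi\'c, Joret, Micek, Morin and Wood~\cite{DDJMMW} proved that for every $D\ge1$ one can delete $O((n\log n)/D)$ vertices from an $n$-vertex planar graph so that the remainder has local density at most $D$. Taking $D=\sqrt n$ in Theorem~\ref{thm:graphs} gives the following statement, which they obtained with $(\log n)^2$ in place of $\log n$.

\begin{corollary}
Every $n$-vertex planar graph has a set of $O(\sqrt n\log n)$ vertices whose deletion leaves a graph of bandwidth $O(\sqrt n\log n)$.
\end{corollary}

The proof of Theorem~\ref{thm:main}(i) is a randomized procedure that uses polynomially many arithmetic operations. It therefore approximates the bandwidth within the factor $O((\log n)^2/\log\log n)$. The earlier guarantees, obtained by semidefinite programming, are $O((\log n)^3\sqrt{\log\log n})$~\cite{DV} and $O((\log n)^3(\log\log n)^{1/4})$~\cite{Lee}. We do not claim that our factor is optimal among all algorithms.

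The estimate~\eqref{eq:upper} is sharp for bounded $D$, and by Theorem~\ref{thm:lower} it is sharp when $(\log n)^{\Omega(1)}\le\log D\le\frac18\log n$. Between these ranges, our bounds in terms of both $n$ and $D$ do not match.

\begin{question}
Is it always true that $\bw(G)\lesssim D(\log n)\big(1+\frac{\log D}{\log\log n}\big)$?
\end{question}

\section{History and proof overview}\label{sec:history}

The upper bounds of~\cite{Fei,Rao,KLMN} use volume-respecting embeddings followed by a random projection to a line. For trees, Gupta~\cite{Gup} bounded the ratio by $O((\log n)^{5/2})$. For caterpillars it is $\Theta(\log n/\log\log n)$, by Feige and Talwar~\cite{FT} and the examples in~\cite{CS,HMM}. Our proof of Theorem~\ref{thm:lower} replaces the hairs of such caterpillars by subdivided expanders.

The upper bound takes its guiding idea from the work of Chang, Naor and Ren~\cite{CNR} on Euclidean distortion. They construct separating sets whose quality at a given place and scale depends only on the ratio between the sizes of two concentric balls. To do so, they select centers in increasing order of this ratio. The logarithms of the ratios then telescope over the scales, as in measured descent~\cite{KLMN}. We use the same two devices, with one difference: here the telescoping has to occur above each point of the \emph{target} line. This is achieved by placing clusters from left to right in increasing order of their growth ratio. We do not use the Arora--Rao--Vazirani chaining that underlies~\cite{CNR}.

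Our other tools are classical. The clusters are found by region growing~\cite{LR,GVY}, with centers chosen as in~\cite{Bar}, and the resulting hierarchy is a relative of the Ramsey partitions of~\cite{MN}. We also use the Calder\'on--Zygmund and Whitney decompositions~\cite{Ste}, and the earliest-deadline rule for scheduling~\cite{Car}.

\subsection{Blocks and ramps}
The function $F$ is a nested expression in minima and maxima of $1$-Lipschitz functions, so the Lipschitz condition is automatic. To lay out a set $S$ on an interval of length about $|S|$, we cut it into clusters and lay these out recursively, side by side. Around each cluster the function has to climb to the level of the later clusters. It does so along a \emph{ramp}, on a thin shell, and the points of that shell must be laid out once more.

A ramp has slope $1$, which leaves no freedom to separate these points. We regain freedom by flattening the ramp near the values at which the shell is concentrated. The flattened parts become new \emph{blocks}, each of which may be placed anywhere in an interval much longer than its size.

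\subsection{From blocks and ramps to Theorem~\ref{thm:main}}
Write $\beta=\log\lambda$. New blocks are inserted by rescheduling everything that is already on the line, and this is done only once in every $\log\beta$ dyadic scales. Between two reschedulings, the local growth guarantee bounds the density of ramps above any point by $O(\beta/L)$ instead of $O((\beta\log\beta)/L)$. Summing over the $O(\log n/\log\beta)$ stages explains the value of $L$. Random shifts prevent new blocks from piling up. For their concentration to be strong enough, each ramp is flattened in two rounds, so that the costly round involves only a $\beta^{-1/2}$ fraction of its points.

\subsection{Conventions}
By~\eqref{eq:density}, distinct points are at distance at least $L$, so we may assume that $n\ge16$. In case (i) we may assume that $\lambda\le n$, and we put $\beta=\log\lambda$. In case (ii) we put $\beta=\log16$ and allow all constants to depend on $N,\Gamma$. After adjusting $K$, in both cases
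\begin{equation}\label{eq:parameters}
e<\beta\le\log n,\qquad L\ge K\frac{\beta\log n}{\log\beta}\ge K\log n .
\end{equation}
Set $A=\lceil\sqrt\beta\,\rceil\ge2$ and $\tau=8\log n$. We will fix a small constant $c>0$ and then take $K$ large in terms of $c$. Implicit constants depend on neither $c$ nor $K$.

\section{Carvings with local growth guarantees}

A \emph{carving} of $T\subset\MM$ is a sequence of disjoint nonempty \emph{cores} $P_1,\ldots,P_m\subset T$, with \emph{widths} $w_i>0$. Its remainders, \emph{clusters} and \emph{shells} are
\[
T_i=T\setminus(P_1\cup\cdots\cup P_{i-1}),\qquad Q_i=\{y\in T_i:\ d(y,P_i)\le w_i\},\qquad H_i=Q_i\setminus P_i .
\]
The carving is \emph{complete} if the cores cover $T$.

\begin{lemma}\label{lem:shell}
Let $x\in T\subset\MM$, $r\ge4w>0$ and $\sigma\ge0$. Write $v(\rho)=|T\cap B(x,\rho)|+\sigma$. Then there is $\rho\in[r/2,r-w]$ such that
\[
v(\rho+w)-v(\rho)\le\frac{8w}{L}\qquad\text{and}\qquad \log\frac{v(\rho+w)}{v(\rho)}\le\frac{8w}{r}\log\frac{v(r)}{v(r/2)} .
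\]
\end{lemma}

\begin{proof}
Consider $\rho=r/2+jw$ for $0\le j<p$, where $p=\lfloor r/(2w)\rfloor\ge r/(4w)$. The two left-hand sides sum to at most $r/L$ and $\log(v(r)/v(r/2))$, respectively. Each inequality therefore fails for fewer than half of these radii.
\end{proof}

In case (ii) we use the following substitute. Given $r$ and $w$ with $s=r/(\Gamma+1)\ge2w$, take the cover at scale $s$ and write $X^+=\{y:d(y,X)\le s/2\}$ for its members $X$. Each point lies in at most $N$ of the sets $X^+$. If $x\in T\cap X$, then $X^+\subset B(x,r)$. By averaging, there is $\rho\in[0,s/2-w]$ for which the core $P=\{y\in T:d(y,X)\le\rho\}\subset B(x,r-w)$ has a shell $H$ of width $w$ with
\begin{equation}\label{eq:nagata}
|H|\le\frac{4w}{s}\big(|T\cap X^+|-1\big)\lesssim\frac wL .
\end{equation}

\begin{prop}\label{prop:cover}
Let $Y\subset T\subset\MM$, and let $r/w$ be at least a sufficiently large constant multiple of $\beta$. Then $T$ has a carving of width $w$ whose cores cover $Y$ and lie within distance $r-w$ of $Y$, such that
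\[
\max_i|H_i|\lesssim\frac wL\qquad\text{and}\qquad \sum_i|H_i|\lesssim\frac{\beta w}{r}|T| .
\]
\end{prop}

\begin{proof}
In case (i), as long as there is a point $x_i\in Y\cap T_i$, apply Lemma~\ref{lem:shell} to $T_i$ and $x_i$ with $\sigma_i=|T\cap B(x_i,r)|/\lambda^2$, and put $P_i=T_i\cap B(x_i,\rho)$. Here $v(r)/v(r/2)\le\lambda^2+1$, so $|H_i|\lesssim(\beta w/r)(|P_i|+\sigma_i)$. The centers are more than $r/2$ apart, so a ball of radius $r$ contains at most $\lambda^2$ of them. Hence $\sum_i\sigma_i\le|T|$, and the result follows.

In case (ii), apply~\eqref{eq:nagata} in turn to each $X$ that still meets $Y\cap T_i$, and use $\sum_X|T\cap X^+|\le N|T|$.
\end{proof}

The next proposition is the local growth guarantee.

\begin{prop}\label{prop:tree}
To every $S\subset\MM$ with $|S|\ge2$ one can assign a complete carving of width $12|S|$, and numbers $0\le k_1\le\cdots\le k_m\lesssim\beta$, such that
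\begin{equation}\label{eq:split}
|Q_i|\le\frac{|S|}2\qquad\text{and}\qquad |H_i|\lesssim\frac{\min\{|S|,k_i|Q_i|\}}{L}.
\end{equation}
Regard $Q_1,\ldots,Q_m$ as the ordered children of $S$, label $Q_i$ by $k(Q_i)=k_i$, and iterate until singletons are reached. Let $\Phi(S)$ be the number of leaves of the resulting tree. Then:
\begin{enumerate}[(a)]
\item $|S|\le\Phi(S)\le(1+O(1/K))|S|\le2|S|$, and the sizes of all the shells in the tree sum to $\Phi(S)-|S|$.
\item Along every downward path $S_0,S_1,\ldots,S_q$ with $q\ge1$,
\[
\sum_{p=1}^qk(S_p)\lesssim\beta+\log\frac{|S_0|}{|S_{q-1}|}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Put $r=r(S)=L|S|/4$ and $w=12|S|$. Each cluster will lie in a ball of radius $r$, so that $|Q_i|\le1+|S|/4$. Thus either $|Q_i|=1$ or $|Q_i|\le2(|Q_i|-1)$, and in both cases $|Q_i|\le|S|/2$. The statement about shells in (a) follows by induction from $\sum_i|Q_i|=|S|+\sum_i|H_i|$.

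In case (i), let $b(S)=\max_{x\in S}|S\cap B(x,r(S))|$. Choose $x_i\in T_i$ to maximize $|T_i\cap B(x_i,r/2)|$, and call the maximum $b_i$. Put
\[
k_i=\min\Big\{\log\frac{b(S)}{b_i},\,2\beta\Big\},
\]
which is nondecreasing in $i$. The set $T_i\cap B(x_i,r)$ is covered by $\lambda^2$ balls of radius $r/2$ centered in $T_i$, so its size is at most $e^{k_i}b_i$. Lemma~\ref{lem:shell} with $\sigma=0$ gives a core with $|H_i|\le 8w/L$ and $|Q_i|\le e^{384k_i/L}|P_i|$. This proves~\eqref{eq:split}.

Since $Q_i\subset T_i$ and $r(Q_i)\le r/2$, we have $b(Q_i)\le b_i$. Therefore
\begin{equation}\label{eq:telescope}
k_i\le\log\frac{b(S)}{b(Q_i)} .
\end{equation}
It follows that $|Q_i|b(Q_i)^{384/L}\le|P_i|b(S)^{384/L}$. By induction $\Phi(S)\le|S|b(S)^{384/L}$, which gives (a) by~\eqref{eq:parameters}. For (b), the last two terms are at most $2\beta$ each. If $q\ge3$, then by~\eqref{eq:telescope} the others sum to at most $\log(b(S_0)/b(S_{q-2}))$, and we have $b(S_0)\le|S_0|$ and $b(S_{q-2})\ge|S_{q-1}|$.

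In case (ii), averaging gives a member $X$ of the cover with $0<|T_i\cap X^+|\le N|T_i\cap X|$. For this $X$, \eqref{eq:nagata} yields~\eqref{eq:split} with $k_i=1$. Both (a) and (b) hold because sizes are at least halved at each step.
\end{proof}

\section{Gluing by lower envelopes}

\begin{lemma}\label{lem:envelope}
Fix a complete carving of $T$ with widths $2a_i$, and numbers $t_i\in\R$. Put $g_i=t_i+d(\cdot,P_i)$. Let $\Theta,f_i,R_i:\MM\to\R$ be $1$-Lipschitz functions such that:
\begin{itemize}
\item $t_i\le\min f_i$, $\ \max f_i\le\min f_{i+1}$, and $g_i-a_i\le R_i\le g_i$;
\item $\Theta\ge\max f_i$ on $P_i$;
\item $\Theta(y)\le g_i(y)-a_i$ whenever $d(y,P_i)>2a_i$.
\end{itemize}
Then $F=\min\{\Theta,\ \min_i\max\{f_i,R_i\}\}$ is $1$-Lipschitz and has the following properties.
\begin{enumerate}[(a)]
\item For every $x\in T$ there is $i$ such that either $x\in Q_i$ and $F(x)=f_i(x)$, or $x\in H_i$ and $F(x)=R_i(x)\in[t_i,\Theta(x)]$.
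\item If $F(y)<\Theta(y)$, then there is $i$ with $d(y,P_i)\le2a_i$ and $F(y)\ge\min f_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $C_i=\max\{f_i,R_i\}$. If $d(y,P_i)>2a_i$, then $C_i(y)\ge\Theta(y)$, which gives (b).

Let $x\in P_j$. Since $R_j(x)\le t_j$, we have $C_j(x)=f_j(x)\le\Theta(x)$. Also $C_i(x)\ge f_j(x)$ if $i>j$ or $d(x,P_i)>2a_i$. Hence $F(x)=C_i(x)$ for some $i\le j$ with $d(x,P_i)\le2a_i$, and then $x\in Q_i$. If $F(x)\ne f_i(x)$, then $F(x)=R_i(x)>t_i$, so $x\notin P_i$.
\end{proof}

\section{Flattening a ramp}

Fix a constant $C_0$ such that the shells in Propositions~\ref{prop:cover} and~\ref{prop:tree} have at most $C_0a/L$ points when their width is $2a$.

\begin{definition}
A \emph{ramp} $(H,g,a,W)$ consists of a set $H\subset\MM$, a $1$-Lipschitz function $g:\MM\to\R$, a number $a>0$ with $|H|\le C_0a/L$, and a possibly empty interval $W$. Its \emph{weight} is $|H|/a$. A \emph{solution} of the ramp is a $1$-Lipschitz function $R$ with $g-a\le R\le g$.

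A \emph{block} $(Q,I,W)$ consists of a nonempty set $Q\subset\MM$, a half-open interval $I$, and a possibly empty interval $W$. A \emph{solution} of the block is a $1$-Lipschitz function $f:\MM\to I$.

In both cases $W$ is called the \emph{window}.
\end{definition}

The window records the only values through which an object can affect the final layout. The goal of this section is the following proposition.

\begin{prop}\label{prop:expand}
A ramp $(H,g,a,W)$ with $H\ne\emptyset$ and weight $\omega$ can be \emph{expanded} into a random finite list of blocks $(Q,I,W')$ and ramps $(H',g',a',W')$, all with $W'\subset W$, so that the following hold.
\begin{enumerate}[(a)]
\item Any solutions of the listed objects can be combined into a solution $R$ of the given ramp with this property: if $x\in H$ and $R(x)\in W$, then some listed object has $x$ in its set, has $R(x)$ in its window, and has a solution whose value at $x$ is $R(x)$.
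\item Every listed block has $|I|\ge64A|Q|$. Moreover $\sum|Q|\lesssim|H|$ and $\sum|H'|\le|H|/4$.
\item For every $t\in\R$ we have $\E e^{\tau X(t)}\le e^{\tau\omega/c}$, where
\[
X(t)=\sum_{\text{blocks with }t\in I\cap W'}\frac{16|Q|}{|I|}+\frac1c\sum_{\text{ramps with }t\in W'}\frac{|H'|}{a'} .
\]
\end{enumerate}
\end{prop}

For an interval $J$, let $J^*$ be the concentric closed interval of length $3|J|$.

\begin{lemma}\label{lem:whitney}
Let $\emptyset\ne H\subset\MM$, $g:\MM\to\R$, $u>0$ and $0<\kappa\le\frac12$. There are a finite family $\JJ$ of disjoint intervals covering $g(H)$, numbers $(t_J)_{J\in\JJ}$, and an increasing $1$-Lipschitz function $\chi:\R\to\R$, such that:
\begin{enumerate}[(a)]
\item $\sum_J|J|\le2|H|/u$, and $|H\cap g^{-1}(J^*)|\le50u|J|$ for each $J$.
\item $s-2|H|/u\le\chi(s)\le s$ for all $s$. If $s\in J^*$, then
\[
s-2|H|/u\le t_J\qquad\text{and}\qquad t_J+\kappa|J|\le\chi(s)\le t_J+8\kappa|J| .
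\]
\item The intervals $I_J=[t_J,t_J+\kappa|J|)$ are disjoint and are ordered as the intervals $J$ are. Each real number lies in at most $18$ of the intervals $W_J=[t_J,t_J+8\kappa|J|]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega$ be the union of the open intervals $E$ with $|H\cap g^{-1}(E)|>u|E|$. It contains $g(H)$. Every compact subset of $\Omega$ is covered by such intervals with overlap at most two, so $|\Omega|\le2|H|/u$.

Let $\delta(s)$ be the distance from $s$ to $\R\setminus\Omega$. Let $\JJ$ consist of those maximal dyadic intervals $J$ with $\inf_J\delta\ge21|J|$ that meet $g(H)$. By maximality, $\inf_J\delta<43|J|$. Thus $J^*$ lies in an open interval of length $50|J|$ that is not contained in $\Omega$, and (a) follows.

Define
\[
\psi(s)=s-(1-\kappa)|\Omega\cap(-\infty,s)|,\qquad \chi=\psi+\frac{\kappa}{10}\delta,\qquad t_J=\psi(\inf J).
\]
Almost everywhere, the slope of $\chi$ is $1$ off $\Omega$ and lies in $[0.9\kappa,1.1\kappa]$ on $\Omega$. Since $\delta(s)\le|\Omega\cap(-\infty,s)|$, we have $s-|\Omega|\le\chi(s)\le s$. For $s\in J^*$,
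\[
20|J|\le\delta(s)\le45|J|\qquad\text{and}\qquad t_J-\kappa|J|\le\psi(s)\le t_J+2\kappa|J| .
\]
Together with $2|J|\le|\Omega|$, this gives (b).

Finally, $\psi$ is strictly increasing, $I_J=\psi(J)$, and $W_J=\psi([\inf J,\inf J+8|J|])$. On the latter interval $14|J|\le\delta\le51|J|$. So a given point lies in such intervals for at most two values of $|J|$, and in at most nine for each value.
\end{proof}

Suppose now that $g$ is $1$-Lipschitz, and put $a_J=8\kappa|J|$. Call a complete carving of $H$ \emph{adapted} if its cores are assigned to members of $\JJ$ in nondecreasing order, and every core $P_i$ assigned to $J$ has width $2a_J$ and satisfies
\[
\forall z\in P_i,\qquad [g(z)-2a_J,\ g(z)+2a_J]\subset J^* .
\]
Divide $I_J$ into consecutive half-open intervals $I_i$, one for each core assigned to $J$, with lengths proportional to $|Q_i|$.

\begin{lemma}\label{lem:adapted}
Given an adapted carving and $1$-Lipschitz functions $f_i:\MM\to I_i$, the hypotheses of Lemma~\ref{lem:envelope} on $\Theta$ and $f_i$ hold with $\Theta=\chi\circ g$, $t_i=t_J$ and $a_i=a_J$. For any admissible $R_i$, the envelope satisfies $g-2|H|/u\le F\le g$. In the second alternative of Lemma~\ref{lem:envelope}(a), we have $F(x)\in W_J$.
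\end{lemma}

\begin{proof}
If $d(y,P_i)\le2a_J$, then $g(y)\in J^*$, so $\sup I_J\le\Theta(y)\le t_J+a_J$. If $d(y,P_i)>2a_J$, let $z$ be a nearest point of $P_i$. Then
\[
\Theta(y)\le\chi\big(g(z)+2a_J\big)+d(y,P_i)-2a_J\le t_J+d(y,P_i)-a_J .
\]
This verifies the hypotheses and the last assertion. The bounds on $F$ follow from Lemma~\ref{lem:envelope}(b) and Lemma~\ref{lem:whitney}(b).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:expand}]
Put
\[
u_1=\frac{4C_0}{L},\qquad u_2=400u_1,\qquad \kappa_1=\frac{c}{\sqrt\beta},\qquad \kappa_2=\frac c\beta .
\]

\emph{First round.} Apply Lemma~\ref{lem:whitney} to $H,g,u_1,\kappa_1$, and note that $2|H|/u_1\le a/2$. Go through $\JJ$ from left to right. For $J$ with midpoint $z_J$, choose $\rho\in[|J|/2,3|J|/2-2a_J]$ such that at most $200u_1a_J$ points of $H$ satisfy $\rho<|g-z_J|\le\rho+2a_J$. This is possible by averaging over at least $|J|/(4a_J)$ disjoint ranges. Take as a core $P_J$ the remaining points with $|g-z_J|\le\rho$, if there are any.

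This is an adapted carving. Denote its clusters and shells by $Q_J$ and $H_J$. Then
\begin{equation}\label{eq:first}
\frac{|Q_J|}{|I_J|}\le\frac{50u_1}{\kappa_1}\lesssim\frac{\sqrt\beta}{cL},\qquad \frac{2|H_J|}{u_2}\le a_J,\qquad \sum_J|Q_J|\lesssim|H|,\qquad \sum_J|H_J|\lesssim\kappa_1|H| .
\end{equation}

\emph{Second round.} For each $J$ with $H_J\ne\emptyset$, apply Lemma~\ref{lem:whitney} to $H_J$, $g_J=t_J+d(\cdot,P_J)$, $u_2$ and $\kappa_2$. Call the resulting family $\JJ_J$, and go through it from left to right. For $J'\in\JJ_J$, apply Proposition~\ref{prop:cover} with $r=|J'|$ and $w=2a_{J'}=16\kappa_2|J'|$. Take $T$ to be the remaining points of $H_J$ in $g_J^{-1}(J'^*)$, and $Y=T\cap g_J^{-1}(J')$. The condition on $r/w$ holds because $c$ is small.

These carvings concatenate to an adapted carving of $H_J$. For the cores assigned to $J'$ we have $\sum_i|H_i|\lesssim c|T|$ and $|T|\le50u_2|J'|$. Hence
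\begin{equation}\label{eq:second}
\frac{|Q_i|}{|I_i|}\le\frac{100u_2}{\kappa_2}\lesssim\frac{\beta}{cL},\qquad \sum_i\frac{|H_i|}{a_{J'}}\lesssim\frac\beta L .
\end{equation}
Summed over $\JJ_J$, the clusters have total size $O(|H_J|)$ and the shells have total size $O(c|H_J|)$.

\emph{The list.} Choose $U$ uniformly from $[0,a/2]$. Subtract $U$ from all the functions $\chi$, from all the numbers $t_J,t_{J'}$, and from all the intervals $I_J,I_i,W_J,W_{J'}$. With these shifted data, list
\begin{itemize}
\item the blocks $(Q_J,I_J,W)$ of the first round;
\item the blocks $(Q_i,I_i,W\cap W_J)$ of the second round;
\item the ramps $(H_i,\ t_{J'}+d(\cdot,P_i),\ a_{J'},\ W\cap W_J\cap W_{J'})$ of the second round.
\end{itemize}

Given solutions of these objects, Lemma~\ref{lem:adapted} and~\eqref{eq:first} provide for each $J$ a $1$-Lipschitz function $R_J$ with $g_J-U-a_J\le R_J\le g_J-U$. If $H_J=\emptyset$, take $R_J=g_J-U$. A second application of Lemma~\ref{lem:adapted} provides $R$ with $g-U-a/2\le R\le g-U$, which is a solution of the given ramp. The remaining assertion of (a) follows by using Lemma~\ref{lem:envelope}(a) twice.

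By~\eqref{eq:parameters}, $L/\beta\ge K\beta/\log\beta\gtrsim KA$. So (b) follows from~\eqref{eq:first}, \eqref{eq:second} and the bounds on the total sizes.

For (c), let $E_1$ be the event that $t$ lies in some $I_J$, and let $E_2$ be the event that $t$ lies in some $W_{J'}$ of the second round. These sets are rigid translates of sets that do not depend on $U$. By Lemma~\ref{lem:whitney}(a) and~\eqref{eq:first},
\[
\prob[E_1]\lesssim\frac{\kappa_1|H|}{u_1a}\lesssim\frac{cL\omega}{\sqrt\beta},\qquad
\prob[E_2]\lesssim\frac{\kappa_2\sum_J|H_J|}{u_2a}\lesssim\frac{c^2L\omega}{\beta^{3/2}} .
\]
Outside $E_1\cup E_2$ we have $X(t)=0$. On $E_1\setminus E_2$ we have $X(t)\lesssim\sqrt\beta/(cL)$. On $E_2$ we have $X(t)\lesssim\beta/(cL)$, by~\eqref{eq:second} and Lemma~\ref{lem:whitney}(c) for both rounds. For large $K$, \eqref{eq:parameters} therefore gives $\tau X(t)\le1$ on $E_1\setminus E_2$ and $\tau X(t)\le\frac12\log\beta$ on $E_2$. Using $e^y-1\le ye^y$,
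\[
\E e^{\tau X(t)}-1\lesssim\frac{cL\omega}{\sqrt\beta}\cdot\frac{\tau\sqrt\beta}{cL}+\frac{c^2L\omega}{\beta^{3/2}}\cdot\frac{\tau\beta}{cL}\cdot\sqrt\beta\lesssim\tau\omega .
\]
This proves (c) if $c$ is small enough.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We begin with a form of the standard guarantee for the earliest-deadline rule.

\begin{lemma}\label{lem:schedule}
Let $\phi:\R\to[1,\infty)$ be a step function. Consider finitely many jobs $S$, each with a size $0<\Phi(S)\le\ell$ and a target interval $[y_S,z_S)$. Suppose that there are functions $\phi_S\ge0$, supported in the targets, with $\int\phi_S=\Phi(S)$ and $\sum_S\phi_S\le\phi$. Then there are disjoint half-open intervals $I(S)\subset[y_S,z_S+\ell)$ with $\int_{I(S)}\phi=\Phi(S)$. Jobs whose targets are disjoint keep their order.
\end{lemma}

\begin{proof}
Reparametrize time by $\int\phi$. This does not shorten any interval, so we may assume that $\phi\equiv1$. Call $S$ available from time $y_S$ on. Whenever no job is running and some job is available, start the available job with the least $z_S$ and run it to completion. This rule preserves the order of jobs with disjoint targets.

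Suppose that $S$ ends at time $z$. Let $[y,z)$ be the longest interval ending at $z$ that is filled by jobs $S'$ with $z_{S'}\le z_S$. Just before $y$, either nothing was running, or a job with a later deadline was running, and that job started no earlier than $y-\ell$. In both cases, all the jobs in $[y,z)$ have targets contained in $[y-\ell,z_S)$. Their total size $z-y$ is thus at most $z_S-y+\ell$.
\end{proof}

\subsection{The construction}
Write $\ell_j=A^j$. The \emph{level} of a set $Q$ is the least $j\ge0$ with $\Phi(Q)\le\ell_j$. Nodes of the trees of Proposition~\ref{prop:tree} are distinguished by their location, even when they are equal as sets.

Each block $(Q,I,W)$ that arises is given a \emph{room}, as follows. One of the three half-open thirds of $I$ contains no endpoint of $W$, so it is either contained in $W$ or disjoint from $W$. Call the block \emph{live} in the first case and \emph{dead} in the second. Since $|I|\ge64A|Q|\ge128$, this third contains a half-open interval $\Lambda$ with even integer endpoints and
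\begin{equation}\label{eq:room}
|\Lambda|\ge\frac{|I|}4\ge8A\Phi(Q).
\end{equation}
This is the room. The \emph{reservation} of a live block is the function that equals $2\Phi(Q)/|\Lambda|\le16|Q|/|I|$ on the left half of $\Lambda$ and vanishes elsewhere. Let $\varrho$ be the sum of the reservations of all the live blocks created so far. Let $\phi_j$ be $1$ plus the sum of the reservations of the live blocks of level at least $j$.

The \emph{$j$-items} are the maximal nodes $S$ with $\Phi(S)\le\ell_j$ in the tree of $\MM$ and in the trees of the live blocks of level at least $j$. We maintain disjoint half-open intervals $I_j(S)$ for the $j$-items, such that $\int_{I_j(S)}\phi_j=\Phi(S)$ and the items of each tree appear in their order in that tree. Initially, $j$ is the level $j_0$ of $\MM$, there are no blocks, and the only item $\MM$ has the interval $[0,\Phi(\MM))$.

For $j=j_0,\ldots,1$, \emph{stage $j$} consists of the following steps. Write $\ell=\ell_{j-1}$.

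\begin{enumerate}[(1)]
\item Start from the $j$-items and their intervals. Whenever a node $S$ with interval $I(S)$ has $\Phi(S)>\ell$, \emph{split} it: divide $I(S)$ from left to right into intervals $I(Q_i)$ for its children, with $\int_{I(Q_i)}\phi_j=\Phi(Q_i)$. For each $i$, put $t_i=\inf I(Q_i)$ and create the \emph{primary} ramp
\begin{equation}\label{eq:primary}
\big(H_i,\ \ t_i+d(\cdot,P_i),\ \ 6|S|,\ \ [t_i,\ \sup I(S)+2\ell]\big).
\end{equation}
Its window has length at most $\Phi(S)+2\ell\le\min\{6|S|,2\ell_j\}$.
\item Expand every new ramp whose set is nonempty by Proposition~\ref{prop:expand}, with fresh randomness, and do the same to all the ramps that this produces. If afterwards $\varrho(t)>1$ for some $t$, then abort.
\item Apply Lemma~\ref{lem:schedule} with $\phi=\phi_{j-1}$ to the $(j-1)$-items, and call the resulting intervals $I_{j-1}(S)$. An item that comes from step (1) has its current interval as its target, and $\phi_S$ is the restriction of $\phi_j$ to that interval. A live block of level $j-1$ has the left half of its room as its target, and $\phi_S$ is its reservation.
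\end{enumerate}

We record three facts about this procedure.

First, a live block created in stage $j$ has its room inside the window of a primary ramp of that stage. By~\eqref{eq:room} its level is at most $j-1$. So $\phi_j$ is not changed by later stages, and every live block is eventually scheduled.

Second, the procedure is finite. By Proposition~\ref{prop:expand}(b) and Proposition~\ref{prop:tree}(a), the ramps that a ramp with set $H$ produces, directly or as primary ramps of its blocks, have sets of total size at most $|H|/4+O(|H|/K)\le|H|/2$. Hence the sets of all the ramps and blocks have total size $O(n)$.

Third, rescheduling never moves a left endpoint to the left, and in stage $j$ it moves a right endpoint by at most $\ell_{j-1}$. Define the \emph{position} of a leaf to be the left endpoint of its final interval. Since $A\ge2$, if a node $S$ has the interval $I(S)$ in step (1) of stage $j$, then
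\begin{equation}\label{eq:drift}
\text{all its leaves have positions in }\big[\inf I(S),\ \sup I(S)+2\ell_{j-1}\big).
\end{equation}
In the same way, the leaves and the primary windows of a live block of level $j$ stay between the left end of its room and the point $2\ell_j$ beyond its midpoint. They thus stay in the room, by~\eqref{eq:room}. Those of $\MM$ stay in $[0,\Phi(\MM)+2\ell_{j_0-1}]\subset[0,6n]$. By induction, every window and every live room lies in $[0,6n]$.

\subsection{Telescoping above a point of the line}

\begin{lemma}\label{lem:pointwise}
For every $t\in\R$, the primary ramps of any one stage whose windows contain $t$ have total weight $O(\beta/L)$.
\end{lemma}

\begin{proof}
The procedure has not aborted before this stage $j$, so $1\le\phi_j\le2$. Call $[t_i,\sup I(S))$ the \emph{stem} of the ramp~\eqref{eq:primary}.

Fix $s\in\R$. The split nodes whose intervals contain $s$ form a downward path $S_0,\ldots,S_{q-1}$; let $S_q$ be the child of $S_{q-1}$ whose interval contains $s$. The ramps of $S_p$ whose stems contain $s$ belong to its children up to and including $S_{p+1}$. The labels of the children are nondecreasing, and their sizes sum to at most $2|S_p|$. So by~\eqref{eq:split} these ramps have total weight $O(k(S_{p+1})/L)$. Since $|S_0|\le A\ell$ and $|S_{q-1}|>\ell/2$, Proposition~\ref{prop:tree}(b) shows that all the ramps whose stems contain $s$ have total weight $O((\beta+\log A)/L)=O(\beta/L)$.

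Now consider a ramp whose window contains $t$. If its stem has length at least $\ell$, then the stem contains one of $t,t-\ell,t-2\ell,t-3\ell$. The previous paragraph accounts for these ramps.

Otherwise $I(Q_i)\subset[t-3\ell,t+\ell]$. The weight of the ramp is $O(\beta|Q_i|/(L|S|))$, and we distribute it equally among the leaves of $Q_i$. At most $8\ell$ leaves are charged, because $\phi_j\le2$. The split ancestors $S$ of a leaf have sizes greater than $\ell/2$, and these sizes at least double at each step upward. So each leaf is charged $O(\beta/(L\ell))$ in total.
\end{proof}

\begin{lemma}\label{lem:success}
The procedure aborts with probability at most $(6n+1)/n^4$.
\end{lemma}

\begin{proof}
The function $\varrho$ is constant on each interval $[t,t+1)$ with $t\in\mathbb Z$, and it vanishes outside $[0,6n]$. Fix an integer $t\in[0,6n]$. When the procedure stops, let $\Sigma_0$ and $\Sigma_1$ be the total weights of, respectively, the primary and the other ramps whose windows contain $t$. There are $O(\log n/\log\beta)$ stages. Lemma~\ref{lem:pointwise} and~\eqref{eq:parameters} therefore give $\Sigma_0\lesssim1/K$, so that $\Sigma_0/c\le\frac12$.

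Consider
\[
Z=\sum\Big(X(t)-\frac\omega c\Big),
\]
where the sum is over the expanded ramps whose windows contain $t$. The data of each ramp are determined before it is expanded, and the number of expansions is bounded. By Proposition~\ref{prop:expand}(c) and successive conditioning, $\E e^{\tau Z}\le1$.

Expansion only shrinks windows, and a live room lies in $I\cap W$. Consequently
\[
Z\ge\varrho(t)+\frac{\Sigma_1}c-\frac{\Sigma_0+\Sigma_1}c\ge\varrho(t)-\frac12 .
\]
Thus $\prob[\varrho(t)>1]\le e^{-\tau/2}=n^{-4}$, and a union bound completes the proof.
\end{proof}

\subsection{The layout}
Fix an outcome in which the procedure does not abort. The final intervals of the leaves are disjoint, each has $\phi_0$-measure $1$, and $\phi_0\le2$. So the positions of distinct leaves differ by at least $\frac12$.

We define functions from the bottom up.
\begin{itemize}
\item For a leaf, $f$ is the constant function equal to its position.
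\item A dead block is solved by a constant in its room. A ramp with an empty set is solved by $g$. Every other ramp is solved as in Proposition~\ref{prop:expand}(a).
\item For a split node $S$, let $\Theta$ be the largest position of a leaf of $S$. Let $f_S$ be the envelope of Lemma~\ref{lem:envelope}, formed from $\Theta$, the functions $f_{Q_i}$ of its children, and the solutions of the ramps~\eqref{eq:primary}.
\end{itemize}
By induction, $f_S$ takes all its values between the smallest and the largest position of a leaf of $S$. The hypotheses of Lemma~\ref{lem:envelope} hold because the order of the leaves is preserved, and because~\eqref{eq:drift} gives
\[
t_i\le\min f_{Q_i}\qquad\text{and}\qquad \Theta\le\sup I(S)+2\ell\le t_i+6|S| .
\]
In particular, for a live block $(Q,I,W)$ the function $f_Q$ takes values in the room, so it is a solution of that block.

Put $F=f_\MM$, which is $1$-Lipschitz. Fix $x\in\MM$ and write $v=F(x)$. We trace this value downward. Suppose that we are at a split node $S\ni x$ with $f_S(x)=v$. Lemma~\ref{lem:envelope}(a) leads either to a child with the same property, or to a ramp whose set contains $x$, whose solution equals $v$ at $x$, and whose window contains $v$. From such a ramp, Proposition~\ref{prop:expand}(a) leads to another such ramp or to a block with the same three properties. That block is live, since $v$ lies in both its room and its window.

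The descent ends at a leaf $\{x\}$ whose position is $v$. Distinct points of $\MM$ end at distinct leaves. This proves Theorem~\ref{thm:main}.\qed

\section{An impossibility result}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Put $N=2^k$. Fix a $3$-regular graph on $N$ vertices in which every set $U$ with $|U|\le N/2$ has at least $h|U|$ outgoing edges, where $h>0$ is a universal constant; see~\cite{HLW}. Its diameter is $O(k)$. Set
\[
s=\Big\lfloor\frac m{\log_2m}\Big\rfloor,\qquad \ell_i=m^{4i},\qquad p_i=m^2\ell_i .
\]
For $1\le i\le s$, a \emph{gadget of type $i$} is obtained from this expander by replacing each edge with a path of $\ell_i$ edges. It has between $N\ell_i$ and $2N\ell_i$ vertices. We call its $N$ original vertices \emph{branch vertices}.

Take a path with vertices $1,\ldots,N\ell_{s+1}$, called the \emph{spine}. For each spine vertex that is divisible by $p_1$, let $i\le s$ be the largest index such that $p_i$ divides it. Join that vertex by one edge to a branch vertex of a new gadget of type $i$. The resulting graph $G$ has maximum degree $4$ and at most $(N+1)N\ell_{s+1}\le2^{7m}$ vertices.

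\emph{Local density.} Let $r\ge1$. Within a gadget of type $i$, a ball of radius $r$ has $O(r2^{r/\ell_i})$ vertices, and also at most $2N\ell_i$ vertices. Using the first bound if $r\le k\ell_i/2$ and the second otherwise, we see that it has $O(Nr/k)$ vertices.

A ball of radius $r$ in $G$ contains at most $2r+1$ spine vertices. It meets at most two gadgets whose type satisfies $p_i>2r$. For each other type $i$ it meets at most $4r/p_i$ gadgets, and all of these together have at most $8sNr/m^2\le8Nr/k$ vertices. So $D(G)\lesssim N/k$.

\emph{Bandwidth.} Fix a numbering of bandwidth $b$. We may assume that $b\le Nm$. Let $T_{s+1}$ be the real interval spanned by the numbers of the spine vertices. We construct intervals $T_{s+1}\supset T_s\supset\cdots\supset T_1$ with $|T_i|\ge N\ell_i/4$, and for each $i\le s$ a gadget of type $i$ that has $\Omega(N)$ edges crossing every non-integer point of $T_i$.

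Given $T_{i+1}$, some spine vertex is numbered within $b$ of its midpoint. An entire gadget of type $i$ lies within graph distance $3p_i$ of that vertex. The numbers of this gadget are within $4bp_i\le N\ell_{i+1}/8$ of the midpoint, so they lie in $T_{i+1}$. Let $T_i$ be the interval of those $t$ that have at least a third of the vertices of the gadget on each side. Then $|T_i|\ge N\ell_i/3-2\ge N\ell_i/4$.

Fix a non-integer $t\in T_i$. Let $U$ be the set of branch vertices of the gadget to the left of $t$, and let $q$ be the number of its subdivided edges that cross $t$. At most $3|U|/2$ subdivided edges lie entirely to the left of $t$. Hence
\[
\Big(q+\frac32|U|\Big)(\ell_i+1)\ge\frac{N\ell_i}3 ,
\]
so either $q\ge N/12$ or $|U|\ge N/18$. The same holds on the right of $t$. If each side contains at least $N/18$ branch vertices, then $q\ge hN/18$ by expansion. In every case $q\gtrsim N$, as required.

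A non-integer point of $T_1$ is therefore crossed by $\Omega(sN)$ gadget edges. Their left endpoints occupy at most $b$ positions, and each vertex belongs to at most three gadget edges. Thus $b\gtrsim sN\asymp2^km/\log m$.
\end{proof}

\end{document}
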